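\documentclass[a4paper,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{coro}{Corollary}[section]
\newcommand{\ve}{\varepsilon}
\newcommand{\dd}{{\rm d}}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\Inf}{\operatorname{Inf}}

\begin{document}

\title{\bf\Large Trapping and anomalous exponents for some diffusions\\ in stationary time-varying random environments}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent
{\small{\bf Abstract}\; We study a Brownian particle in a one-dimensional Gaussian potential which is, at each time, a smoothed fractional Brownian motion of index $1-\eta$, and whose Fourier mode $k$ relaxes at rate $|k|^z$. This environment is stationary, Markovian and mixing. For every $z>1$, every coupling constant and all sufficiently small $\eta>0$, we prove that the displacement at time $t$ has exact order $t^{1/z}$, with no logarithmic correction. The motion is therefore subdiffusive when $z>2$ and superdiffusive when $z<2$, while the Taylor--Kubo formula predicts an almost ballistic motion in both cases. When $z=2$ it is diffusive but does not homogenize. The proof builds barriers at every scale, by an induction which combines the extremes of log-correlated fields with a decision tree inequality.}

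\medskip
\noindent
{\small{\bf Key words}\; Dynamical random environment $\cdot$ Trapping $\cdot$ Subdiffusion $\cdot$ Passive particle $\cdot$ Edwards--Wilkinson dynamics $\cdot$ Sharp threshold}

\tableofcontents

\section{Introduction}

A particle in a frozen one-dimensional random potential is trapped by the wells and moves logarithmically slowly \cite{Sin,Schu,Brox}. When the medium is refreshed quickly, the wells disappear and the motion is diffusive. In between lie the slowly mixing media, where large wells live longer than small ones. Laws of large numbers are known for several of them \cite{BHT,CKR}. Whether trapping can produce anomalous fluctuations there has been explored numerically in \cite{AT}, and is put forward as an open problem in \cite{BHKT}.

Here we show that it can, and we find the exact order of the displacement, for a standard family of Gaussian media with slowly decaying correlations. No weak coupling limit is taken.

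\subsection{The fractional media}

Fix $z>1$, $\eta\in(0,1/2]$ and $\lambda>0$. Let $\chi\geq0$ be a smooth even function, supported in $\{1/2\leq|k|\leq2\}$, with $\sum_{j\in\mathbb Z}\chi^2(2^jk)=1$ for $k\neq0$. The ultraviolet cutoff $\Psi(k):=\sum_{j\geq0}\chi^2(2^jk)$ equals $1$ for $0<|k|\leq1$ and vanishes for $|k|\geq2$. Let $u$ be the stationary centred Gaussian field on $\R^2$ with
\begin{equation}\label{cov}
\E[u(t,x)u(0,0)]=\lambda^2\int_\R e^{-|k|^z|t|}\cos(kx)\,|k|^{2\eta-1}\Psi(k)\,\dd k,
\end{equation}
and set $V(t,x):=-2\int_0^xu(t,y)\,\dd y$. For each $t$, the potential $V(t,\cdot)$ is a smoothed fractional Brownian motion of Hurst index $1-\eta$. Its Fourier modes are independent Ornstein--Uhlenbeck processes, so that a well of width $\ell$ lives for a time of order $\ell^z$. The Wiener medium corresponds to $\eta=1/2$ and the Edwards--Wilkinson dynamics to $z=2$. Ensembles of this form are classical in turbulent transport \cite{FK,CGHKV}.

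\subsection{Brox's and Offret's results}

In a frozen Wiener potential $\theta$, Schumacher \cite{Schu} and Brox \cite{Brox} proved that the displacement is of order $\log^2t$. Offret \cite{Off} considered the time-dependent potential $t^{-\beta}\theta(x)$. He obtained a Gaussian limit on the scale $\sqrt t$ for $\beta>1/4$, and a quenched law which keeps depending on the environment for $\beta=1/4$. In the critical case his process becomes, after rescaling, a diffusion in a stationary dynamical Wiener medium to which a quadratic potential is added. That quadratic term supplies the confinement. In the medium \eqref{cov} there is no such term, and any confinement has to come from the environment.

\subsection{Two competing predictions}

If the particle felt the field at a fixed point, as in the Taylor--Kubo formula, its displacement would be of the order of $\int_0^tu(s,0)\,\dd s$, namely $t^{1-\eta/z}$. Limits of this type are proved under weak coupling in \cite{FK} for incompressible flows, and in \cite{JM} for a walk on the exclusion process. If instead the particle is held by the wells which survive up to time $t$, its displacement should be of order $t^{1/z}$. The second scale is the smaller one exactly when $z>1+\eta$, and trapping is expected to prevail in that range.

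For $(\eta,z)=(1/2,2)$ the trapping scale is predicted, up to disputed logarithmic factors, in \cite{BP,Huv}. The closest rigorous result is due to Huveneers and Simenhaus \cite{HS}. They prove trapping at scale $\sqrt t$ when a Brownian potential evolves by the heat equation \emph{without noise}. That medium becomes smoother with time, and the sign of the drift provides the barriers. For stationary symmetric media, polynomial lower bounds on the fluctuations are obtained in \cite{BHKT}.

In a stationary medium the small scales are constantly renewed, and the forces which they exert are much larger than the slope of a large well. They act as a heat bath whose temperature grows with the scale and is comparable to the height of the wells. The main problem is to show that this temperature does not outgrow the wells.

\subsection{Overview of the article}

Section \ref{s2} contains the results and the strategy of the proofs, and Section \ref{s3} their consequences. General tools are collected in Section \ref{s4}. The barriers are constructed in Section \ref{s5}. The upper and lower bounds are proved in Sections \ref{s6} and \ref{s7}.

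\section{Model and statement of results}\label{s2}

\subsection{Diffusions in a fluctuating fractional potential}

Let $B$ be a standard Brownian motion independent of $u$. We consider
\begin{equation}\label{sde}
\dd X_t=\dd B_t-\tfrac12\partial_xV(t,X_t)\,\dd t=\dd B_t+u(t,X_t)\,\dd t,\qquad X_0=0.
\end{equation}
The field $u$ is continuous, smooth in $x$, and grows sublinearly in $x$, locally uniformly in $t$. Hence \eqref{sde} has a unique global solution. We write $P_u$ for its quenched law and $\P$ for the joint, or annealed, law.

\subsection{Trapping at the scale of the medium}

\begin{thm}\label{upper}
For all $z>1$ and $\lambda>0$ there exists $\eta_0\in(0,z-1)$ with the following property. For every $0<\eta\leq\eta_0$ there exist $c,C>0$ such that, for all $t\geq1$ and $R\geq1$,
\begin{equation}\label{tail}
\P\Big(\sup_{s\leq t}|X_s|\geq R\,t^{1/z}\Big)\leq C\exp\big(-cR^{\eta/2}\big).
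\end{equation}
Moreover, the processes $\{T^{-1/z}X_{Ts}:0\leq s\leq1\}$ are tight in ${\rm C}([0,1];\R)$ under $\P$ as $T\to\infty$.
\end{thm}

The modes of wavelength about $\ell$ exert a force of order $\ell^{-\eta}$. We prove by induction on the dyadic scale $\ell$ that, for a large constant $A$, an opposing force $A\ell^{-\eta}$ is likely to prevent the modes below $\ell$ from carrying the particle across a distance $\ell$ within time $\ell^z$. The induction has three parts.

First, for small $\eta$ the field is almost log-correlated. The sum of $s$ consecutive scales has typical size $\sqrt s$ but extremes of size $s$. Thus $O(A)$ scales are enough to produce the force $A$ in many places, and the induction hypothesis turns these places into barriers (Lemma \ref{dense}).

Second, these barriers restrict the region which the particle explores. This allows us to show that an opposing force of order only $\sqrt A$ already fixes the direction of its motion (Proposition \ref{sharp}). The top $O(A)$ scales contribute through their standard deviation $\sqrt A$, and all the finer scales together contribute $O(1)$.

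Third, a renormalization in time, which uses only spatial decorrelation, converts this into a long-lived barrier (Proposition \ref{long}). The gain from $A$ to $\sqrt A$ pays for the passage to a larger scale.

Several tools are borrowed. The second part rests on the inequality of O'Donnell, Saks, Schramm and Servedio \cite{OSSS}, applied with a randomized exploration as in \cite{DRT}. Truncation and white noise blocks are used as in \cite{MV}. The use of crossing events for walks in dynamical media follows \cite{BHT,BHKT}.

\subsection{Nondegeneracy and dependence on the environment}

\begin{thm}\label{lower}
Under the assumptions of Theorem \ref{upper}, there exist $c,C>0$ such that, for all $t\geq1$ and $0<\ve\leq1/3$,
\begin{equation}\label{anti}
\sup_{x\in\R}\P\big(x<X_t\leq x+\ve t^{1/z}\big)\leq C\ve\log^3(1/\ve)
\end{equation}
and
\begin{equation}\label{noself}
\Var\big(P_u(X_t>0)\big)\geq c.
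\end{equation}
\end{thm}

When $z>1+\eta$, the medium seen from a frame moving at speed $\ve t^{1/z-1}$ can be coupled to the original one, with an error which a Cameron--Martin shift of norm about $\ve$ dominates. Combining a shear with a change of measure is a familiar device for directed polymers, see for instance \cite{BTV}.

\section{Application to anomalous scaling}\label{s3}

\subsection{Associated asymptotic behaviours}

\begin{coro}\label{cor}
Under the assumptions of Theorem \ref{upper}, the following hold.
\begin{enumerate}
\item For every $p>0$ there exist $c,C>0$ such that $c\,t^{p/z}\leq\E|X_t|^p\leq C\,t^{p/z}$ for all $t\geq1$.
\item For almost every $u$, we have $\log\big(\sup_{s\leq t}|X_s|\big)/\log t\to1/z$, $P_u$-almost surely.
\item Every annealed limit point of $t^{-1/z}X_t$ is atomless. There is no sequence of times along which the quenched law of $t^{-1/z}X_t$ converges in probability to a deterministic law.
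\end{enumerate}
\end{coro}

\begin{proof}
The first point follows from \eqref{tail} and \eqref{anti}. The second follows from the Borel--Cantelli lemma with $t=2^k$, $R=k$ and $\ve=k^{-2}$. Limit points are atomless by \eqref{anti}. A deterministic quenched limit would be such a limit point, so $P_u(X_t>0)$ would converge to a constant, contradicting \eqref{noself}.
\end{proof}

Every exponent in $(0,1)$ is thus attained, although the Taylor--Kubo exponent $1-\eta/z$ is close to $1$. To our knowledge, the case $z>2$ is the first proof of subdiffusivity for a uniformly elliptic diffusion in a stationary and mixing Gaussian dynamical potential.

\subsection{Particles sliding on an Edwards--Wilkinson interface}

For $z=2$, equation \eqref{sde} describes a particle sliding on an Edwards--Wilkinson interface driven by spatially correlated noise. Corollary \ref{cor} gives $\E X_t^2\asymp t$, without logarithmic correction, and rules out a quenched central limit theorem with a deterministic limit. As in the critical case of \cite{Off}, the environment remains visible on the diffusive scale.

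Two questions are left open. Our $\eta_0$ is small and not explicit, and the Wiener case $\eta=1/2$ is not covered. The proof needs a long range of scales with comparable amplitudes, although we expect the result whenever $z>1+\eta$. Also, we do not prove that the scaling limit is unique.

\section{Preliminaries of Theorems \ref{upper} and \ref{lower}}\label{s4}

In Sections \ref{s4} and \ref{s5}, the positive constants $c,C$ depend only on $z$, $\lambda$, $\chi$ and on fixed auxiliary functions. In particular they do not depend on $\eta$.

\subsection{Decomposition of the medium into scales}

Set $\ell_j:=2^j$, $\tau_j:=2^{zj}$, $a_j:=2^{-\eta j}$ and
\[
\phi(t,x):=\mathbf 1_{t\geq0}\,\frac{\lambda}{\sqrt\pi}\int_\R e^{-t|k|^z}\cos(kx)\,|k|^{\eta+\frac{z-1}2}\chi(k)\,\dd k .
\]
On $\{t\geq0\}$, $\phi$ and its derivatives decay faster than any power, uniformly in $\eta$. Let $W_j$, $j\geq0$, be independent white noises on $\R^2$. By Plancherel's formula, the covariance $\Gamma$ of $\phi*W_j$ is given by \eqref{cov} with $\chi^2$ in place of $\Psi$. We may therefore take
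\[
u=\sum_{j\geq0}u_j,\qquad u_j(t,x):=a_j\,(\phi*W_j)(t/\tau_j,x/\ell_j).
\]
Note that $c\leq\Gamma(0,0)\leq C$, and that $\Gamma(0,x)\to0$ as $|x|\to\infty$, uniformly in $\eta$. We write $u_{\leq n}:=u_0+\dots+u_n$ and $u_{>n}:=u-u_{\leq n}$.

Fix a smooth function $\vartheta:\R^2\to[0,1]$, even in $x$, supported in $[-1,1]^2$ and equal to $1$ on $[-1/2,1/2]^2$. For $r\geq1$, the truncated field $u^{(r)}_{\leq n}$ is obtained from $u_{\leq n}$ by replacing, at level $n-s$, the kernel $\phi$ by $\phi\,\vartheta\big(\cdot/(r2^{s/2})\big)$. Its restrictions to spatial intervals at distance more than $2r\ell_n$ are independent. All these fields are stationary, and their laws are invariant under the \emph{reflection} $b(t,x)\mapsto-b(t,-x)$.

We use three classical facts on centred Gaussian processes \cite{LT}.
\begin{itemize}
\item \emph{Concentration.} If the variances are at most $\sigma^2$, the supremum deviates from its mean by more than $y\sigma$ with probability at most $2e^{-y^2/2}$.
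\item \emph{Sudakov's bound.} The maximum of $k$ variables at mutual ${\rm L}^2$-distance at least $\delta$ has mean at least $c\delta\sqrt{\log k}$.
\item \emph{Dudley's bound}, in the following form. Let $q$ vanish for $t<0$ and be ${\rm C}^1$ on $\{t\geq0\}$, and set $\|q\|:=\sup_{t\geq0,\,x}(1+t+|x|)^3(|q|+|\partial_tq|+|\partial_xq|)$. Then $q*W_j$ has variance at most $C\|q\|^2$, and its increments at distance $\delta\leq1$ have variance at most $C\|q\|^2\delta$. Hence its expected oscillation on a square of side $\delta\leq1$ is at most $C\|q\|\sqrt\delta$, and the expected supremum of its modulus over $M\geq2$ unit squares is at most $C\|q\|\sqrt{\log M}$.
\end{itemize}

An \emph{$n$-cell} is a translate of $[0,\tau_n]\times[0,\ell_n]$. An \emph{$(n,M)$-box}, with $M\geq2$, is a rectangle covered by at most $M$ $n$-cells.

\begin{lem}\label{gauss}
There exists $r_0$ such that the following hold for every $(n,M)$-box $D$.
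\begin{enumerate}
\item[\rm(i)] For $1\leq s\leq n+1$, we have $\E\sup_D|u_{n-s+1}+\dots+u_n|\leq Cs\sqrt{s+\log M}\,a_{n-s+1}$. The same bound holds for the truncated fields and for the derivatives in $x$. Also, $\E\sup_D|u_{>n}|\leq C\eta^{-1}a_n\sqrt{\log M}$.
\item[\rm(ii)] For $r\geq r_0$ and $y\geq1/2$, we have $\P\big(\sup_D|u_{\leq n}-u_{\leq n}^{(r)}|>ya_n\big)\leq Me^{-r^2y^2}$.
\item[\rm(iii)] For $s,y\geq1$, the oscillation of $u_{n+1}+\dots+u_{n+s}$ on an $n$-cell exceeds $Cya_n$ with probability at most $e^{-y^2}$.
\end{enumerate}
\end{lem}

\begin{proof}
The box $D$ is covered by $CM2^{(1+z)s}$ cells of level $n-s$, and by $M$ cells of any higher level. Summing Dudley's bound over the levels gives (i).

For (ii), the part of the kernel removed at level $n-s$ has norm at most $Cr^{-4}4^{-s}$, and $a_{n-s}\leq2^{s/2}a_n$. By concentration, on one cell of that level the error exceeds $ya_n2^{-s/2}/4$ with probability at most $\exp(-cr^8y^24^s)$. We sum over the cells and over $s$, and take $r_0$ large.

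For (iii), an $n$-cell lies in a square of side $2^{-i}$ in the coordinates of level $n+i$. That level contributes at most $Ca_n2^{-i/2}$ to the expected oscillation and to the standard deviation of the increments. We conclude by concentration.
\end{proof}

\subsection{Crossing probabilities}

Let $b$ be a continuous drift, locally Lipschitz in $x$, and let $D=[t_0,t_1]\times[x_0,x_1]$. Let $Z$ solve $\dd Z=\dd B+b(t,Z)\,\dd t$, started from $(t_0,x_0)$ and reflected upwards at $x_0$. We denote by $\mathcal C(b,D)$ the event that $Z$ reaches $x_1$ by time $t_1$, and by $\pi(b,D)$ its probability for fixed $b$. We use two properties.

\smallskip\noindent
{\bf Comparison.} Suppose that a path $Y$ goes from $x_0$ to $x_1$ during a subinterval of $[t_0,t_1]$, and that meanwhile $\dd Y\leq\dd B+b(t,Y)\,\dd t$ whenever $Y\in(x_0,x_1)$. Then $\mathcal C(b,D)$ occurs. Indeed, Gronwall's lemma gives $Y\leq Z$ during the last passage of $Y$ from $x_0$ to $x_1$, as long as $Z<x_1$. Consequently $\pi(b,D)$ depends only on $b|_D$, increases with $b$ and with the time interval, and decreases with the space interval.

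\smallskip\noindent
{\bf Product bound.} If $D_1,\dots,D_k\subset D$ are disjoint rectangles with the same time interval as $D$, then
\begin{equation}\label{prod}
\pi(b,D)\leq\prod_{i=1}^k\pi(b,D_i).
\end{equation}
Indeed, by the strong Markov property and comparison, once $Z$ has reached the left side of $D_i$ it reaches the right side in time with conditional probability at most $\pi(b,D_i)$.

\smallskip
For $F\in\R$ we set
\[
p_n(F;T,R):=\E\,\pi\big(u_{\leq n}+Fa_n,[0,T]\times[0,R]\big).
\]
By stationarity and reflection, the same quantity controls translated rectangles, and also leftward crossings with drift at least $u_{\leq n}-Fa_n$.

\begin{lem}\label{dec}
Let $r\geq r_0$ and let $D_1,\dots,D_k$ be translates of $[0,T]\times[0,R]$. Assume that they lie in an $(n,M)$-box and that their space intervals are at mutual distance at least $3r\ell_n$. Then
\[
\E\prod_{i=1}^k\pi\big(u_{\leq n}+(F-2)a_n,D_i\big)\leq\big(p_n(F;T,R)+Me^{-r^2}\big)^k+Me^{-r^2}.
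\]
\end{lem}

\begin{proof}
By Lemma \ref{gauss}(ii), outside an event of probability $Me^{-r^2}$ we have on the box
\[
u_{\leq n}+(F-2)a_n\leq u^{(r)}_{\leq n}+(F-1)a_n\leq u_{\leq n}+Fa_n.
\]
The variables $\pi(u^{(r)}_{\leq n}+(F-1)a_n,D_i)$ are independent, and the claim follows.
\end{proof}

\subsection{The O'Donnell--Saks--Schramm--Servedio bound}

Let $\omega=(\omega_Q)$ be a countable family of independent random elements. An \emph{exploration} reveals finitely many of them, one at a time. The next index, and the decision to stop, depend only on what has been revealed. Let $\delta_Q$ be the probability that $\omega_Q$ is revealed. Let $\omega^Q$ be $\omega$ with $\omega_Q$ resampled, and set $\Inf_Q(g):=\E|g(\omega)-g(\omega^Q)|$. The following is the two-function inequality of \cite{OSSS}. We recall its proof, since our coordinates are not discrete.

\begin{lem}\label{osss}
If $f$ takes values in $[0,1]$ and is determined by the exploration, and if $g$ is bounded and measurable, then $\Cov(f,g)\leq\sum_Q\delta_Q\Inf_Q(g)$.
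\end{lem}

\begin{proof}
Let $Q_1,\dots,Q_\nu$ be the revealed indices. Let $\omega^{(k)}$ be $\omega$ with the coordinates $Q_1,\dots,Q_k$ taken from an independent copy. Given the whole exploration, $\omega^{(\nu)}$ has the unconditioned law of $\omega$, so it is independent of $f(\omega)$. Hence
\[
\Cov(f,g)=\E\big[f(\omega)\big(g(\omega)-g(\omega^{(\nu)})\big)\big]\leq\sum_{k\geq1}\E\big[\mathbf 1_{k\leq\nu}\,|g(\omega^{(k-1)})-g(\omega^{(k)})|\big].
\]
The first $k-1$ steps determine the event $\{k\leq\nu,\,Q_k=Q\}$. Given these steps, on this event, $(\omega^{(k-1)},\omega^{(k)})$ has the unconditioned law of $(\omega,\omega^Q)$. Summing over $k$ and $Q$ gives the result.
\end{proof}

\section{Preliminaries of Theorem \ref{upper}}\label{s5}

Throughout this section $A$ is an integer, large enough in terms of $z$, $\lambda$, $\chi$, and
\[
0<\eta\leq A^{-2}.
\]
The constants $c,C$ do not depend on $A$. Our aim is to prove, for all $n\geq0$, the barrier property
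\[
(\mathcal H_n)\qquad p_n(-A;\tau_n,\ell_n)\leq1/4 .
\]

\subsection{Barriers created by the medium}

\begin{lem}\label{dense}
There exist $c_0\in(0,1)$ and $C_0\geq1$, independent of $A$, with the following property. If $(\mathcal H_j)$ holds and $s\geq C_0A$ is an integer, then
\[
\E\,\pi\big(u_{\leq j+s}+(A+\sqrt s)a_j,\,[0,\tau_j]\times[0,2^{s/2}\ell_j]\big)\leq2^{-c_0s}.
\]
\end{lem}

\begin{proof}
Set $w:=u_{j+1}+\dots+u_{j+s}$, $d:=2^{s/4}$ and $\sigma^2:=\min(s,1/\eta)$. For $A\geq C_0$ we have $\sigma^2\geq C_0A$. For integers $0\leq i\leq d-1$, let $x_i:=id\ell_j$ and $\zeta_i:=w(0,x_i)/a_j$. Then $\Var\zeta_i\leq C\sigma^2$ and, for $i\neq i'$,
\[
\E(\zeta_i-\zeta_{i'})^2=2\sum_{k=1}^s4^{-\eta k}\big(\Gamma(0,0)-\Gamma(0,(i-i')d2^{-k})\big)\geq\Gamma(0,0)\sum_{1\leq k\leq s/5}4^{-\eta k}\geq c\sigma^2 .
\]
Choose $s$ disjoint groups of at least $2^{s/5}$ indices. By Sudakov's bound and concentration, with probability at least $1-se^{-cs}$ each group contains an index with $\zeta_i\leq-c\sigma\sqrt s$. By Lemma \ref{gauss}(iii), with probability at least $1-de^{-s}$ the field $w$ oscillates by at most $C\sqrt s\,a_j$ on every cell $[0,\tau_j]\times[x_i,x_i+\ell_j]$.

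Since $\sigma\sqrt s\geq C_0A$ and $\sigma\geq\sqrt{C_0}$, for $C_0$ large we have $c\sigma\sqrt s\geq2A+2+(C+1)\sqrt s$. On both events there are therefore $s$ cells on which
\[
u_{\leq j+s}+(A+\sqrt s)a_j\leq u_{\leq j}-(A+2)a_j .
\]
They can be selected as a function of $w$, which is independent of $u_{\leq j}$. Their mutual distances are at least $3s\ell_j$. Conditionally on $w$, we apply \eqref{prod}, Lemma \ref{dec} with $r=s$ and $M=2^s$, and $(\mathcal H_j)$. The conditional crossing probability is at most $(1/4+2^se^{-s^2})^s+2^se^{-s^2}\leq2^{-s}$. Adding the exceptional probabilities gives the result.
\end{proof}

In Lemma \ref{short} and Propositions \ref{sharp} and \ref{long}, we set $m:=\lceil A^{3/5}\rceil$ and assume that
\begin{equation}\label{standing}
n\geq m\qquad\text{and}\qquad(\mathcal H_j)\text{ holds for all }j\leq n .
\end{equation}
We also set $T_*:=2^{zA}\tau_n$.

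\begin{lem}\label{short}
There exists $T_0\in[e^{-CA}\tau_n,\tau_n]$ such that $p_n(A+2;T_0,A^4\ell_n)\leq e^{-A^2/2}$.
\end{lem}

\begin{proof}
Let $s:=\lceil C_0A\rceil$. If $n\geq s$, take $T_0:=\tau_{n-s}$. Lemma \ref{dense} gives $p_n(A+4;T_0,\ell_n)\leq1/4$. We conclude by \eqref{prod} and Lemma \ref{dec}, with $k=A^2$, $r=A$ and $M=A^4$.

If $n<s$, take $T_0:=1$. By Lemma \ref{gauss}(i) and concentration, $|u_{\leq n}|\leq A^3$ on $[0,1]\times[0,A^4\ell_n]$ except with probability $e^{-cA^5}$. A crossing then forces $B$ to oscillate by at least $A^4/2$ on $[0,1]$.
\end{proof}

\subsection{A sharp threshold for the direction of motion}

\begin{prop}\label{sharp}
Let $\widetilde X$ solve \eqref{sde} with $u$ replaced by $u_{\leq n}-\frac A4a_n$. Then, for all $0<T\leq T_*$,
\begin{equation}\label{return}
\P(\widetilde X_T>3\ell_n)\leq e^{-c\sqrt A}.
\end{equation}
\end{prop}

\begin{proof}
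The proof has four steps. The estimates are uniform in a parameter $F\in[0,A]$. We set
\[
N_0:=\lceil T_*/T_0\rceil,\qquad R:=3N_0A^4\ell_n,\qquad K:=R/\ell_n,\qquad D:=[0,T_*]\times[-2R,2R].
\]
Then $N_0,K\leq e^{CA}$, and $D$ is an $(n,e^{CA})$-box.

\medskip\noindent
{\bf Step 1.} \emph{The Brownian motion can be replaced by a field with short-range dependence in space.}

\smallskip
Let $L:=\ell_n^{1/4}$ and $\Delta:=\ell_n^{-1/2}$. Let $\varphi$ be a smooth even function supported in $[-1,1]$ with $\int\varphi^2=1$. Let $\xi_k:=\varphi*w_k$, $k\geq0$, where the $w_k$ are new independent white noises on $\R$. Define
\[
\xi(t,x):=\Delta^{-1/2}\xi_k(x/L)\quad\text{for }k\Delta\leq t<(k+1)\Delta,\qquad\tilde u:=u^{(A)}_{\leq n}+\xi .
\]
The law of $\tilde u$ is invariant under spatial translations and reflection. Let $\gamma^x$ solve the ordinary differential equation
\begin{equation}\label{ode}
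\dot\gamma^x_t=\tilde u(t,\gamma_t^x)-Fa_n,\qquad\gamma^x_0=x.
\end{equation}
Write $\gamma:=\gamma^0$ and $S:=T\wedge\inf\{t:|\gamma_t|\geq R\}$.

The position $\gamma_{k\Delta}$ depends only on the $W_j$ and on $\xi_0,\dots,\xi_{k-1}$. Hence the variables $\zeta_k:=\xi_k(\gamma_{k\Delta}/L)$ are independent standard normal variables, independent of the $W_j$. Let $\beta$ be a concatenation of Brownian bridges of length $\Delta$, independent of each other and of everything else. Then
\[
B_t:=\int_0^t\Delta^{-1/2}\zeta_{\lfloor s/\Delta\rfloor}\,\dd s+\beta_t
\]
is a Brownian motion independent of $u$. We use it to define $\widetilde X$ and the crossing events. The path $Y:=\gamma+\beta$ satisfies
\[
\dd Y_t=\dd B_t+\big(u_{\leq n}(t,Y_t)-Fa_n+e_t\big)\dd t,
\]
where, for $k\Delta\leq t<(k+1)\Delta$,
\[
e_t=\big[u^{(A)}_{\leq n}-u_{\leq n}\big](t,\gamma_t)+\big[u_{\leq n}(t,\gamma_t)-u_{\leq n}(t,Y_t)\big]+\big[\xi(t,\gamma_t)-\xi(t,\gamma_{k\Delta})\big].
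\]

Let $\Lambda:=\ell_n^{1/100}$. Let $\mathcal G$ be the event that the five quantities
\[
|u^{(A)}_{\leq n}|,\qquad|\partial_xu_{\leq n}|,\qquad\Delta^{1/2}|\xi|,\qquad L\Delta^{1/2}|\partial_x\xi|,\qquad\Delta^{-1/2}|\beta|
\]
are at most $\Lambda$ on $D$. Since $A\leq n^2$, their suprema have mean at most $Cn^2$, and the underlying variances are at most $Cn$. As $n\geq A^{3/5}$ is large, concentration gives
\begin{equation}\label{good}
\P(\mathcal G^c)\leq e^{-A^2}2^{-n}.
\end{equation}
Let $\mathcal E:=\sup_D|u_{\leq n}-u^{(A)}_{\leq n}|$. On $\mathcal G$ and up to time $S$, we have $|\beta|\leq1$, and $\gamma$ moves by at most $3\Lambda\Delta^{1/2}\leq1$ during each time step. Therefore
\begin{equation}\label{err}
|e_t|\leq\mathcal E+\Lambda^2\Delta^{1/2}+3\Lambda^2/L\leq\mathcal E+a_n/2\qquad\text{on }\mathcal G,\text{ for }t\leq S.
\end{equation}
By Lemma \ref{gauss}(ii), $\P(\mathcal E>ya_n)\leq e^{CA-A^2y^2}$ for $y\geq1/2$.

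\medskip\noindent
{\bf Step 2.} \emph{For a time interval $I$, let $\mathcal R(I)$ be the oscillation of $\gamma$ on $I\cap[0,S]$. There exist constants $c_1,C_1>0$ such that}
\begin{align}
\P\big(\textstyle\sup_{t\leq T}|\gamma_t|\geq R\big)&\leq e^{-A},\label{exit}\\
\E\,\mathcal R(I)&\leq C2^{-c_1s}\ell_n&&\text{if }|I|\leq\tau_{n-s},\ s\in\mathbb N,\ C_1A\leq s\leq n,\label{range}\\
\E\,\mathcal R(I)&\leq C&&\text{if }I=[k\Delta,(k+1)\Delta].\label{range0}
\end{align}

On $\mathcal G\cap\{\mathcal E\leq a_n/2\}$ and up to time $S$, the drift of $Y$ differs from $u_{\leq n}$ by at most $(A+1)a_n$. Suppose that $|\gamma|$ reaches $R$ by time $T$. Then $Y$ oscillates by more than $2A^4\ell_n$ in one of $N_0$ time windows of length $T_0$, before time $S$. In that window it crosses, in one of the two directions, an interval of the grid of mesh $A^4\ell_n$ in $[-2R,2R]$. There are at most $CN_0^2$ possibilities. By comparison and Lemma \ref{short}, each has probability at most $e^{-A^2/2}$. This proves \eqref{exit}.

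For \eqref{range}, take $C_1\geq C_0$, $c_1:=c_0/4$ and $h:=2^{-c_1s}\ell_n$, so that $h\geq\max(1,2^{s/2}\ell_{n-s})$. On $\mathcal G\cap\{\mathcal E\leq(\sqrt s-1)a_n\}$, the drift of $Y$ differs from $u_{\leq n}$ by at most $(A+\sqrt s)a_{n-s}$. If moreover $\mathcal R(I)>4h$, then $Y$ crosses during $I$ one of at most $CK2^{c_1s}$ grid intervals of length $h$. By Lemma \ref{dense} with $j=n-s$, each such crossing has probability at most $2^{-4c_1s}$. Since $\mathcal R(I)\leq2R$ always,
\[
\ell_n^{-1}\E\,\mathcal R(I)\leq4\cdot2^{-c_1s}+CK^22^{-3c_1s}+2K\big(\P(\mathcal G^c)+e^{CA-A^2s/4}\big).
\]
Choose $C_1$ so large that $K\leq2^{c_1C_1A}$. Together with \eqref{good}, this gives \eqref{range}. Finally, for a single time step, $\E\,\mathcal R(I)\leq1+2R\,\P(\mathcal G^c)\leq C$.

\medskip\noindent
{\bf Step 3.} \emph{An exploration from a random starting point rarely reveals a given small block.}

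\smallskip
Let $s_1:=3\lceil C_1A\rceil$. We divide the randomness of $\tilde u$ into independent blocks $Q$ of three kinds:
\begin{itemize}
\item one \emph{coarse} block, made of all the $W_j$ with $n-s_1<j\leq n$ and $j\geq0$;
\item the restrictions of $W_{n-s}$ to the unit lattice squares, for $s_1\leq s\leq n$, called blocks of \emph{depth} $s$;
\item the restrictions of the $w_k$ to the unit lattice intervals, called \emph{thermal} blocks.
\end{itemize}
Accordingly $\tilde u=\sum_Qv_Q$, with independent centred Gaussian fields $v_Q$. Let $\sigma_Q(t,x)$ be the standard deviation of $v_Q(t,x)$. Using the decay of $\phi$ and $\eta s_1\leq1$, we have, uniformly in $(t,x)$,
\begin{equation}\label{sig}
\sigma_{\rm coarse}\leq C\sqrt A\,a_n,\qquad\sum_{\text{depth }s}\sigma_Q\leq C2^{\eta s}a_n,\qquad\sum_{\text{thermal}}\sigma_Q\leq C\Delta^{-1/2}.
\end{equation}

For a block other than the coarse one, $v_Q$ vanishes outside a closed rectangle $I_Q\times J_Q$, which we call its \emph{zone}. For a thermal block, $I_Q$ is a time step and $|J_Q|=3L$. At depth $s$, the sides are at most $3A2^{s/2}\tau_{n-s}$ and $3A2^{s/2}\ell_{n-s}$. They are therefore at most $\tau_{n-s'}$ and $\ell_{n-s'}$, where $s':=\lfloor s/3\rfloor\geq C_1A$.

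For $x\in[0,\ell_n]$, let $f_x$ be the indicator of the event
\[
\{\textstyle\sup_{t\leq T}|\gamma^x_t-x|\geq R\}\cup\{\gamma_T^x>x\}.
\]
Since $F\geq0$, monotonicity and reflection give $\P(\gamma^x_T>x)\leq1/2$. With \eqref{exit}, this yields $\E f_x\leq3/4$.

We determine $f_x$ as follows. First reveal the coarse block. Solve \eqref{ode} using only the revealed blocks, until the graph of the solution touches the zone of an unrevealed block. Reveal such a block, chosen by a fixed rule, and continue. Stop at time $T$, or when the solution reaches $x\pm R$. The solution so constructed is $\gamma^x$, and finitely many blocks are revealed.

A block other than the coarse one is revealed only if its zone meets the stopped graph of $\gamma^x$. Moreover $\gamma^x-x$ has the law of $\gamma$. The revealment probability, averaged over $x\in[0,\ell_n]$, therefore satisfies
\[
\bar\delta_Q\leq\ell_n^{-1}\big(|J_Q|+\E\,\mathcal R(I_Q)\big).
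\]
By Step 2, this is at most $C2^{-c_1s/3}$ at depth $s$, and at most $CL/\ell_n$ for a thermal block. The coarse block has $\bar\delta_Q=1$. Since $\eta\leq c_1/6$, we get from \eqref{sig} that
\begin{equation}\label{key}
\sup_{t,x}\sum_Q\bar\delta_Q\,\sigma_Q(t,x)\leq C\sqrt A\,a_n+Ca_n\sum_{s\geq0}2^{-c_1s/6}+C\ell_n^{-1/2}\leq C\sqrt A\,a_n .
\end{equation}

\medskip\noindent
{\bf Step 4.} \emph{A differential inequality.}

\smallskip
Let $\psi$ be smooth and nondecreasing, equal to $0$ on $(-\infty,\ell_n]$ and to $1$ on $[2\ell_n,\infty)$. Set
\[
g:=\psi(\gamma_T),\qquad G(F):=\E g,\qquad\rho_t:=\psi'(\gamma_T)\exp\Big(\int_t^T\partial_x\tilde u(s,\gamma_s)\,\dd s\Big)\geq0 .
\]
The derivative of $g$ with respect to the drift, in a direction $v$, is $\int_0^T\rho_t\,v(t,\gamma_t)\,\dd t$. By Tonelli's theorem, $G$ is absolutely continuous, and for almost every $F$
\begin{equation}\label{russo}
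G'(F)=-a_n\,\E\int_0^T\rho_t\,\dd t .
\end{equation}

To bound the influences we use the Maurey--Pisier rotation \cite{Pis}. Let $v_Q'$ be an independent copy of $v_Q$, and replace $v_Q$ by $v_Q\cos\theta+v'_Q\sin\theta$ for $\theta\in[0,\pi/2]$. The resulting field has the law of $\tilde u$. Its derivative in $\theta$ is independent of it and has the law of $v_Q$. Integrating in $\theta$ gives
\begin{equation}\label{inf}
\Inf_Q(g)\leq\frac\pi2\,\E\int_0^T\rho_t\,\sigma_Q(t,\gamma_t)\,\dd t .
\end{equation}

If $g>0$, then $\gamma^x_T\geq\gamma_T>\ell_n\geq x$, and so $f_x=1$. Hence $\Cov(f_x,g)=G(F)(1-\E f_x)\geq G(F)/4$. We apply Lemma \ref{osss} and average over $x$, noting that $g$ does not depend on $x$. By \eqref{inf}, \eqref{key} and \eqref{russo},
\[
\tfrac14G(F)\leq\sum_Q\bar\delta_Q\Inf_Q(g)\leq-C\sqrt A\,G'(F).
\]
It follows that $G(F)\leq\exp(-cF/\sqrt A)$ on $[0,A]$.

Now take $F=A/4-1$. Outside an event of probability $3e^{-A}$, the event $\mathcal G$ holds, $\mathcal E\leq a_n/2$ and $S=T$. Then \eqref{err} and Gronwall's lemma give $\widetilde X_T\leq Y_T\leq\gamma_T+1$. Therefore $\P(\widetilde X_T>3\ell_n)\leq G(A/4-1)+3e^{-A}$, which proves \eqref{return}.
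\end{proof}

\subsection{From short times to long times}

\begin{prop}\label{long}
We have $p_n(-A/2;\tau_{n+m},\ell_{n+m})\leq1/8$.
\end{prop}

\begin{proof}
Let $\ve=e^{-c\sqrt A}$ be the bound in \eqref{return}, and let $N:=\lfloor\ve^{-1/3}\rfloor$. Set
\[
T_i:=N^iT_0,\qquad R_i:=7^i\cdot3NA^4\ell_n,\qquad F_i:=A/4+2i .
\]
Let $J$ be the first index with $T_J\geq T_*$. Since $T_*/T_0\leq e^{CA}$, we have $J\leq C\sqrt A$. We claim that
\begin{equation}\label{claim}
p_n(-F_i;T_i,R_i)\leq\ve,\qquad0\leq i\leq J .
\end{equation}
For $i=0$ this follows from Lemma \ref{short}. Assume it for some $i<J$. Let $b:=u_{\leq n}-F_ia_n$, $I_k:=[kT_i,(k+1)T_i]$ and $x_k:=R_i+3k\ell_n$. Note that $x_k\leq2R_i$ for $k\leq N$. By \eqref{claim} and Proposition \ref{sharp}, with probability at least $1-3N\ve$ the following hold for all $0\leq k<N$:
\begin{itemize}
\item[(a)] neither $\mathcal C(b,I_k\times[0,R_i])$ nor $\mathcal C(b,I_k\times[2R_i,3R_i])$ occurs;
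\item[(b)] the unreflected solution with drift $b$ started from $(kT_i,x_k)$ is at most $x_{k+1}$ at time $(k+1)T_i$.
\end{itemize}

Let $Z$ be the solution with drift $b$, started from $(0,0)$ and reflected at $0$. On this event, $Z_{kT_i}\leq x_k$ for all $k\leq N$, by induction on $k$. Indeed, if $Z$ visits $0$ during $I_k$, then by (a) it stays below $R_i$ for the rest of $I_k$. Otherwise it solves the unreflected equation on $I_k$, and (b) applies. By (a) again, $Z$ does not reach $3R_i$ by time $NT_i$. Thus
\[
p_n(-F_i;T_{i+1},3R_i)\leq3N\ve .
\]
We now apply \eqref{prod} and Lemma \ref{dec} to the intervals $[0,3R_i]$ and $[4R_i,7R_i]$, with $r=A$ and $M\leq e^{CA}$. This gives
\[
p_n(-F_{i+1};T_{i+1},R_{i+1})\leq\big(3\ve^{2/3}+e^{CA-A^2}\big)^2+e^{CA-A^2}\leq\ve,
\]
which proves \eqref{claim}. Finally, $F_J\leq A/2$, $T_J\geq T_*\geq\tau_{n+m}$ and $R_J\leq e^{C\sqrt A}\ell_n\leq\ell_{n+m}$. The proposition follows by monotonicity.
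\end{proof}

\subsection{Barriers at every scale}

\begin{prop}\label{all}
If $A$ is large enough and $\eta\leq A^{-2}$, then $(\mathcal H_n)$ holds for all $n\geq0$.
\end{prop}

\begin{proof}
Suppose first that $n<2m$, so that $a_n\geq1/2$. By Lemma \ref{gauss}(i), the supremum of $|u_{\leq n}|$ on an $n$-cell has mean at most $CA^{9/10}$. With probability at least $7/8$, we thus have $u_{\leq n}-Aa_n\leq-\mu$ on the cell, where $\mu:=A/4$.

Let $Z$ be a reflected Brownian motion with drift $-\mu$, and let $f(x):=e^{2\mu x}-2\mu x-1$. Then $f(Z_t)-2\mu^2t$ is a local martingale. Hence
\[
\pi\big(-\mu,[0,\tau_n]\times[0,\ell_n]\big)\leq2\mu^2\ell_n^z/f(\ell_n).
\]
For $A$ large this is at most $1/8$, uniformly in $n$, which gives $(\mathcal H_n)$.

Next, assume \eqref{standing}. By Lemma \ref{gauss}(i), the supremum of $|u_{n+1}+\dots+u_{n+m}|$ on an $(n+m)$-cell has mean at most $CA^{9/10}a_n$. It is therefore at most $Aa_n/4$ with probability at least $7/8$. Since $a_{n+m}\geq3a_n/4$, on this event
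\[
u_{\leq n+m}-Aa_{n+m}\leq u_{\leq n}-\tfrac A2a_n
\]
on the cell. Proposition \ref{long} then gives $(\mathcal H_{n+m})$. The result follows by strong induction.
\end{proof}

\section{Proof of Theorem \ref{upper}}\label{s6}

Fix $A$ as in Proposition \ref{all} and set $\eta_0:=\min(A^{-2},(z-1)/2)$. From now on, constants may depend on $\eta\in(0,\eta_0]$.

Let $j\geq0$, let $s$ be a large integer, and set $n:=j+s$. The rectangle $D:=[0,\tau_j]\times[0,2^{4s}\ell_j]$ is an $(n,2^{3s})$-box. It contains $2^s$ spatial translates of $[0,\tau_j]\times[0,2^{s/2}\ell_j]$ at mutual distance at least $3\cdot2^s\ell_n$. By Proposition \ref{all} and Lemma \ref{dense}, each of them has mean crossing probability at most $1/4$ for the drift $u_{\leq n}+3a_j$. Since $a_n\leq a_j$, the bound \eqref{prod} and Lemma \ref{dec} with $r=2^s$ give
\[
\E\,\pi(u_{\leq n}+a_j,D)\leq e^{-c2^s}.
\]
The field $u_{>n}$ has variance at most $Ca_n^2$, and $a_j=2^{\eta s}a_n$. By Lemma \ref{gauss}(i) and concentration,
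\[
\P\big(\textstyle\sup_D|u_{>n}|>a_j\big)\leq Ce^{-c4^{\eta s}}.
\]
Hence $\E\,\pi(u,D)\leq Ce^{-c4^{\eta s}}$. Given $t\geq1$ and a large $R$, choose the smallest $j$ with $\tau_j\geq t$ and the largest $s$ with $2^{4s+1}\leq R$. After adjusting $C$ to cover bounded values of $R$, we obtain
\begin{equation}\label{cross}
\E\,\pi\big(u,[0,t]\times[0,Rt^{1/z}]\big)\leq C\exp(-cR^{\eta/2}),\qquad t,R\geq1 .
\end{equation}
Comparison and reflection now give \eqref{tail}.

For tightness, let $\delta\in(0,1)$ and $T\geq1/\delta$, and cover $[0,T]$ by consecutive windows of length $\delta T$. Suppose that $\sup_{s\leq T}|X_s|<\delta^{-1}T^{1/z}$, and that before time $T$ the path $X$ oscillates by more than $2\delta^{1/(2z)}T^{1/z}$ in some window. Then it crosses one of at most $C\delta^{-3}$ rectangles to which \eqref{cross} applies, with $t=\delta T$ and $R=\delta^{-1/(2z)}$. By \eqref{tail} and \eqref{cross}, the probability of such an oscillation tends to $0$ with $\delta$, uniformly in $T\geq1/\delta$. This proves tightness.\hfill$\Box$

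\section{Proof of Theorem \ref{lower}}\label{s7}

Fix $t\geq1$ and let $n$ be the smallest integer with $\tau_n\geq t$, so that $t^{1/z}\leq\ell_n<2t^{1/z}$. Set $\Pi_x(u):=P_u(X_t>x)$.

\subsection{Shear and change of measure}

\begin{lem}\label{shear}
For every $\Lambda\geq1$ there exists $C>0$, independent of $t$, with the following property. For $0<\ve\leq\Lambda$, $R\geq2\Lambda$, $y\geq1$ and $x\in\R$, setting $\kappa:=C\ve R^\eta(y+\sqrt{\log R})$,
\[
\P(x-\ve\ell_n<X_t\leq x)\leq\sqrt{(e^{\kappa^2}-1)\Var\Pi_x(u)}+e^{-y^2}+\P\Big(\sup_{s\leq t}|X_s|\geq\tfrac12R\ell_n\Big).
\]
\end{lem}

\begin{proof}
Let $v:=\ve\ell_n/t$ and $D:=[0,t]\times[-R\ell_n,R\ell_n]$. The process $Y_s:=X_s+vs$ is the diffusion with drift $\hat u(s,w):=u(s,w-vs)+v$. We first couple $\hat u$ to a copy of $u$.

For $j\leq n$, set $v_j:=v\tau_j/\ell_j$, so that $v_j\leq2^z\ve2^{-(z-1)(n-j)}$. Let $W_j'$ be the image of $W_j$ under the area-preserving map $(s,w)\mapsto(s,w+v_js)$. It is again a white noise, and
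\[
(\phi*W_j)(s,w-v_js)=(\phi_j*W_j')(s,w),\qquad\text{where }\phi_j(s,w):=\phi(s,w-v_js).
\]
The rapid decay of $\phi$ and its derivatives gives $\|\phi_j-\phi\|\leq Cv_j$. Let $u'$ be built as $u$, with $W_j'$ in place of $W_j$ for $j\leq n$. It has the law of $u$ and is independent of $B$.

Consider the centred Gaussian field $\hat u-v-u'$ on $D$. By Dudley's bound, level $n-i$ contributes at most
\[
C\ve a_n2^{-(z-1-\eta)i}\sqrt{i+\log R}
\]
to the expected supremum of its modulus. Level $n+i$, for $i\geq1$, contributes at most $C\ve a_n2^{-i}\sqrt{\log R}$, by the mean value theorem and $vt=\ve\ell_n$. The standard deviations obey the same bounds without the square roots. These series converge because $z>1+\eta$. For the same reason, $v\leq2^z\ve\ell_n^{1-z}\leq2^z\ve a_n$. By concentration, with probability at least $1-e^{-y^2}$,
\begin{equation}\label{dom}
\hat u\leq u'+F\quad\text{on }D,\qquad\text{where }F:=C\ve a_n\big(y+\sqrt{\log R}\big).
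\end{equation}

Choose a level $k$ with $\ell_k\leq CR\ell_n$ such that $\Gamma(s/\tau_k,w/\ell_k)\geq\Gamma(0,0)/2$ on $D$, and set
\[
h(s,w):=\frac{2F\,\Gamma(s/\tau_k,w/\ell_k)}{\Gamma(0,0)},\qquad\mathcal N:=\frac{2F\,(\phi*W_k)(0,0)}{a_k\Gamma(0,0)}.
\]
Then $h\geq F$ on $D$. If \eqref{dom} holds and $\sup_{s\leq t}|X_s|<R\ell_n/2$, the graph of $Y$ stays in $D$. By Gronwall's lemma, $Y$ then lies below the solution with drift $u'+h$ started from $0$. Hence
\begin{equation}\label{shift}
\P(X_t>x-\ve\ell_n)\leq\E\,\Pi_x(u+h)+e^{-y^2}+\P\Big(\sup_{s\leq t}|X_s|\geq\tfrac12R\ell_n\Big).
\end{equation}
We have $h(s,w)=\Cov(u(s,w),\mathcal N)$. Since $a_n/a_k\leq CR^\eta$, we also have $\Var\mathcal N\leq\kappa^2$ for a suitable constant in the definition of $\kappa$. The Cameron--Martin formula and the Cauchy--Schwarz inequality give
\[
\E\,\Pi_x(u+h)=\E\big[\Pi_x(u)\,e^{\mathcal N-\frac12\Var\mathcal N}\big]\leq\P(X_t>x)+\sqrt{(e^{\kappa^2}-1)\Var\Pi_x(u)} .
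\]
Together with \eqref{shift}, this proves the lemma.
\end{proof}

\subsection{Annealed and quenched consequences}

To prove \eqref{anti}, take $\Lambda=1$, $y^2=\log(1/\ve)$ and $R=(C\log(1/\ve))^{2/\eta}$. For $C$ large, \eqref{tail} shows that the last term in Lemma \ref{shear} is at most $C\ve$. Moreover $\kappa\leq C\ve\log^{5/2}(1/\ve)$, which is bounded. Since $\Var\Pi_x(u)\leq1$ and $\ell_n\geq t^{1/z}$, we obtain \eqref{anti}.

To prove \eqref{noself}, use \eqref{tail} to choose $\Lambda$, independent of $t$, such that $\P(\sup_{s\leq t}|X_s|\geq\Lambda\ell_n)\leq1/10$. Apply Lemma \ref{shear} with $x=0$, $\ve=\Lambda$, $R=2\Lambda$ and $y=2$. The annealed law of $X_t$ is symmetric, so the left-hand side is at least $1/2-1/10$. Therefore
\[
\sqrt{(e^{\kappa^2}-1)\Var\Pi_0(u)}\geq\tfrac25-e^{-4}-\tfrac1{10}\geq\tfrac14 .
\]
As $\kappa$ does not depend on $t$, this gives \eqref{noself}.\hfill$\Box$

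\end{document}
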